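\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cN{\mathcal N}\def\cF{\mathcal F}\def\cP{\mathcal P}\def\cG{\mathcal G}
\def\cQ{\mathcal Q}\def\cJ{\mathcal J}\def\cT{\mathcal T}
\def\<{\langle}\def\>{\rangle}
\def\tr{\operatorname{tr}}\def\diag{\operatorname{diag}}\def\spn{\operatorname{span}}

\title{Smale's 17th problem over the reals:\\ square systems of arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $d-1$ random homogeneous polynomial equations in $d$ real variables. Montanari and Subag solved this square system in polynomial time when the maximal degree is at least $d^2$. For smaller degrees their algorithm needs order $\sqrt{d\log d}$ fewer equations. We remove this deficit: a deterministic polynomial time algorithm solves the square system, for all degrees, with probability as close to one as desired. When the maximal degree is at most $d^2$, a randomized version runs in time $N^{1+o(1)}$, where $N$ is the input size.
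\end{abstract}

\tableofcontents

\section{Introduction and main result}

Smale's 17th problem \cite{Sma} asks for a uniform algorithm that approximates a zero of a random square polynomial system in polynomial time on average. The complex case is settled. This paper concerns the real case, which Smale also raised.

Let $F=(F_1,\dots,F_n)$ consist of the polynomials
\[
F_i(x)=\sum_{k_1+\dots+k_d=p_i}\Big(\frac{p_i!}{k_1!\cdots k_d!}\Big)^{1/2}a^{(i)}_{k_1,\dots,k_d}\,x_1^{k_1}\cdots x_d^{k_d},\qquad x\in\R^d,
\]
where the $a^{(i)}_{k_1,\dots,k_d}$ are independent standard real Gaussians and $p_i\ge2$. We look for a zero on the unit sphere, and call the system square if $n=d-1$. Put $p=\max_ip_i$ and $N=\sum_i\binom{d+p_i-1}{p_i}$. The input is the list of the $N$ coefficients, and the model of computation is a Blum--Shub--Smale machine with square roots. As in \cite{MS}, an algorithm \emph{solves} the system if it returns an approximate solution (Section~\ref{sec:apx}) when a zero exists, and FALSE otherwise.

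Montanari and Subag \cite[Theorem 1]{MS} solve the system with probability $1-\varepsilon$ in time $C(\varepsilon,\varepsilon')N^{5.5+\varepsilon'}$. They allow $n=d-1$ if $p\ge d^2$ or if $d$ is bounded. In the remaining range, which contains all systems of bounded degree, they take $n=\lfloor d-A\sqrt{d\log d}\rfloor$ for an absolute constant $A$. The recent survey \cite{Su3} reports the same bound, and we know of no improvement, even for quadrics. Our main result treats square systems throughout.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $\varepsilon>0$ there is a deterministic algorithm which, for all $d\ge2$, $n=d-1$ and all degrees, solves $F(x)=0$ with probability at least $1-\varepsilon$ in at most $C(\varepsilon)N^C$ operations.
\end{theorem}

We deduce it in Section~\ref{sec:proof} from the next result. A randomized algorithm may draw independent standard Gaussian numbers.

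\begin{theorem}\label{thm:rand}
Let $n=d-1$ and $p\le d^2$. There is a randomized algorithm that uses $N^{1+o(1)}$ operations, uniformly in the degrees as $d\to\infty$, and always returns either an approximate solution or FALSE. It returns an approximate solution with probability at least $1-C(\log d)^{-c}$, for absolute constants $C,c>0$.
\end{theorem}

The number of equations is the largest possible, since for $n\ge d$ there is almost surely no zero. The exponent of $N$ in Theorem~\ref{thm:rand} is that of reading the input.

Like those of \cite{MS}, these guarantees hold in probability. We do not obtain an algorithm that is correct on almost every input and has polynomial \emph{expected} running time, which is the strictest reading of Smale's question. Our failure probability also decays more slowly than the one proved in \cite{MS} for underdetermined systems. The constants are not optimized and are far too large for practical use.

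\subsection{Approximate solutions}\label{sec:apx}
For a unit vector $x$ let $\Phi(x)=(x+v)/|x+v|$, where $v\perp x$ solves $F(x)+\nabla F(x)v=0$. Set $\Phi(x)=x$ if $\nabla F(x)|_{x^\perp}$ is singular. Following \cite{MS}, $x$ is an \emph{approximate solution} if some zero $z$ on the sphere satisfies $|\Phi^i(x)-z|\le2^{1-2^i}|x-z|$ for all $i\ge0$.

\subsection{Orthogonal walks: degrees above a power of $\log d$}
We reserve $k$ equations, denoted $G$, and solve the others, denoted $P$, by a walk with mutually orthogonal increments. Each step meets fresh Gaussian coefficients, so the Jacobian in the unused directions evolves as an Ornstein--Uhlenbeck process.

A regularized Newton step removes the part of the residual that lies along large singular values. We then take many short steps along directions that the Jacobian nearly annihilates. These barely change the residual, but they rotate the singular vectors, after which most of the residual can again be removed.

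Each step uses up one direction, and polylogarithmically many steps are needed. So the walk finds zeros of $P$ when $k$ is polylogarithmic. Among $\exp(k^{O(1)})$ such zeros, one nearly solves $G$ as well. This number is $N^{o(1)}$ once $p$ exceeds a power of $\log d$.

\subsection{Reusing directions: small degrees}
For small degrees we need $k\le(\log d)^c$, which is less than the number of steps. The used directions must therefore be recovered. The walk is arranged so that it never observes both the value and the Jacobian at an intermediate point. This leaves independent Gaussian noise in the derivative along every used direction. We deduce that the early directions can later serve as essentially linear variables. A choice of signs keeps $G$ small along the way.

\subsection{Earlier work}
The complex problem was solved by continuation methods, through the work of Shub and Smale \cite{SS}, Beltr\'an and Pardo \cite{BP}, B\"urgisser and Cucker \cite{BC}, and Lairez \cite{L1}. Lairez \cite{L2} later reached average complexity $N^{1+o(1)}$. Over the reals, Subag \cite{Su2} showed that zeros exist with probability $1-O(d^{-1/2})$. The limits on Lipschitz algorithms proved in \cite{MS3} concern mixtures of degrees and do not conflict with our results.

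Several of our tools come from elsewhere. Orthogonal increments were used for spin glasses in \cite{Su1} and for random equations in \cite{MS2}. Conditioning on the history of an iteration goes back to Bolthausen \cite{Bol}. The regularized step is that of Levenberg and Marquardt. Lemma~\ref{lem:noise} is in the spirit of \cite{SST}, and the repeated conditioning in Lemma~\ref{lem:hit} resembles the reduction to spread families in \cite{ALWZ}. Extracting randomness from the input is Lairez's idea \cite{L1}, and replacing random reals by coin tosses is studied in \cite{CKKLW}.

\section{Preliminaries}

Until Section~\ref{sec:proof} we assume that $n=d-1$, $p\le d^2$, and $d$ is large. The parameters $k$ and $K$ tend to infinity and are at most a power of $\log d$. We write $|\cdot|$ for the Euclidean norm, $\Pi_V$ for the orthogonal projection onto $V$, and $M^+$ for the pseudoinverse.

Let $\theta_i=p_i-1$, and divide $F_i$ by $\sqrt{p_i\theta_i}$. This changes neither the zeros nor $\Phi$. At a unit vector, the tangential first derivatives of $F_i$ now have variance $1/\theta_i$, and its mixed tangential second derivatives have variance $1$. Let $P$ be the first $m=n-k$ equations and $G$ the last $k$. By \cite[Lemma 2.1]{MS} and homogeneity, with probability $1-Ce^{-d/C}$,
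\begin{equation}\label{eq:global}
\|\nabla^jF(x)\|_{\rm op}\le Cp^j\sqrt{d\log p}\qquad(|x|\le1+1/p,\ j\le3).
\end{equation}

\subsection{Regularized norms}
For an $m_1\times m_2$ matrix $M$ and $\lambda>0$, define
\begin{gather}
R_\lambda(M)=(MM^\top+\lambda^2)^{-1},\qquad X_\lambda(M)=\tr R_\lambda(M),\notag\\
\cN_\lambda(M)=\lambda^2\tr(M^\top M+\lambda^2)^{-1}=\lambda^2X_\lambda(M)+m_2-m_1,\notag\\
\|h\|_{M,\lambda}^2=h^\top R_\lambda(M)h=\min_v\big\{|v|^2+\lambda^{-2}|h-Mv|^2\big\}.\label{eq:norm}
\end{gather}
We also write $X_0(M)=\tr(MM^\top)^{-1}$. The quantity $\cN_\lambda$ is a smoothed count of the singular values below $\lambda$, kernel included.

We use interlacing freely. Restricting $M$ to a subspace of codimension $l$ increases $R_\lambda$, raises $\lambda^2X_\lambda$ by at most $l$, and lowers $\cN_\lambda$ by at most $l$. Deleting $l$ rows lowers $X_\lambda$ and raises $\cN_\lambda$ by at most $l$.

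To a \emph{scale} $\tau>0$ we attach
\[
\kappa(\tau)=k+\sum_{i\le m}\frac{\theta_i\tau}{1+\theta_i\tau},\qquad \lambda(\tau)=\sqrt{\tau\kappa(\tau)}.
\]
The function $\kappa$ increases, $\kappa(\tau)/\tau$ decreases, and $\kappa(\tau)\ge n\min(\tau,1)/4$. With $\Theta=\sum_{i\le m}\theta_i\le np$, we have $\kappa(\tau)-k\le\Theta\tau$, and $\kappa(\tau)-k\ge\Theta\tau/2$ if $p\tau\le1$.

\subsection{Orthogonal walks}
Fix lengths $\delta_1,\dots,\delta_T\in(0,1]$ and put $s_j=\log(1+\delta_j^2)$. A \emph{walk} starts at a fixed unit vector $x_0=e_0$, chooses orthonormal directions $e_1,e_2,\dots$, and visits the unit vectors
\[
x_j=e^{-s_j/2}(x_{j-1}+\delta_je_j).
\]
The coordinates of $x_j$ in this frame are deterministic. Let
\[
V_j=\spn(e_0,\dots,e_j),\qquad f_j=P(x_j),\qquad J_j=\nabla P(x_j)|_{V_j^\perp}.
\]
The direction $e_{j+1}$ may depend on $P$ and $\nabla P$ at points of $V_j$, and on \emph{external} data independent of $P$, such as $G$.

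For $x=\sum_ly_le_l$, sorting monomials by their largest index gives
\begin{equation}\label{eq:expand}
P(x)=P(y_0e_0)+\sum_{j=1}^T\big(y_j\nabla P(\Pi_{V_{j-1}}x)e_j+Y_j(y)\big),
\end{equation}
where $Y_j$ collects the monomials with largest index $j$ that are divisible by $y_j^2$.

Expand $\nabla P(x)|_{e_0^\perp}$ in monomials of $y$ as well. For a monomial with largest index $j$, keep its matrix coefficient on $V_j^\perp$. On $\spn(e_1,\dots,e_j)$, replace it by independent Gaussians with the variances that the kept columns have a priori. This defines a polynomial $A(y)$ whose values are maps $e_0^\perp\to\R^m$. We call the added entries \emph{virtual}, and call \emph{real} everything determined by $P$ and the external data. The virtual entries serve only in the analysis.

Let $\cF_j$ be generated by the external data, $f_0$, $Y_1,\dots,Y_j$, and the coefficients of $A$ with largest index at most $j$. Write $A_j$ for the value of $A$ at $x_j$, and set
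\[
D(t)=\diag(e^{-\theta_it/2}),\quad S(t)^2=\diag\Big(\frac{1-e^{-\theta_it}}{\theta_i}\Big),\quad\text{so that}\quad tD(t)^2\preceq S(t)^2\preceq t.
\]

\begin{lemma}\label{lem:walk}
Given $\cF_j$, the part of $P$ of degree at least two in $V_j^\perp$ has its original law. The entries of $A$ are independent Gaussian fields, with covariance $\<y,y'\>^{\theta_i}/\theta_i$ in row $i$, and they are independent of the $Y_j$. Moreover $J_j=A_j|_{V_j^\perp}$ and
\begin{align}
A_j&=D(s_j)A_{j-1}+S(s_j)\Gamma_j,\label{eq:A}\\
f_j&=e^{-s_j/2}D(s_j)\big(f_{j-1}+\delta_jJ_{j-1}e_j\big)+\xi_j.\label{eq:f}
\end{align}
Here $\Gamma_j$ is a standard Gaussian matrix, virtual on $e_1,\dots,e_j$. The vector $\xi_j$ is centered Gaussian, with independent coordinates of variance at most $s_j^2$. The two are independent of each other and of $\cF_{j-1}$.
\end{lemma}
\begin{proof}
Use induction on $j$. The direction $e_j$ is $\cF_{j-1}$-measurable. The real coefficients added to $\cF_j$ are those of monomials of degree at least two in $V_{j-1}^\perp$ and at most one in $V_j^\perp$. By rotational invariance they have their original law and are independent of the remaining ones. The recursions follow by homogeneity. The variance of the $i$-th coordinate of $\xi_j$ is $\P\{{\rm Bin}(p_i,1-e^{-s_j})\ge2\}/(p_i\theta_i)\le s_j^2$.
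\end{proof}

The first assertion and the recursions remain true if $f_0$ and $A_0=J_0$ are arbitrary fixed data.

\section{Descent along the walk}\label{sec:descent}

The \emph{soft space} of a matrix $M$ at threshold $\mu\ge0$ is a subspace of maximal dimension on which $|Mw|\le\mu|w|$. One is found exactly, in $O(d^3)$ operations, by diagonalizing the form $|Mw|^2-\mu^2|w|^2$ by congruence. A \emph{soft step} from $x_j$ draws $e_{j+1}$ uniformly from the unit sphere of the soft space of $J_j$.

Certain indices $j$ are \emph{checkpoints}, and each carries a scale $\tau$. There the walk uses the predicted Jacobian $\hat J_j=\hat A_j|_{V_j^\perp}$, where $\hat A_j=D(s_j)A_{j-1}$. This is computable from $J_{j-1}$. We set $\hat J_0=J_0$. The \emph{test} at the checkpoint is
\begin{equation}\label{eq:test}
\|f_j\|^2_{\hat J_j,\lambda(\tau)}\le K^{-10}\tau .
\end{equation}

\medskip\noindent\textbf{A $K$-round}, from a checkpoint $j$ of scale $\tau$.
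\begin{enumerate}
\item Abort if \eqref{eq:test} fails. Otherwise let $v$ be the minimizer in \eqref{eq:norm} for $h=-f_j$, and let $w$ be a unit vector in the soft space of $\hat J_j$.
\item \emph{Correction step.} With $\delta^2=K^{-9}\tau$, choose $\beta$ with $|v+\beta w|=\delta$ and step by $\delta e_{j+1}=v+\beta w$.
\item Take $L=K^{40}$ soft steps, each of squared length $K^{-30}\tau$. The final index is a checkpoint of scale $\tau/K$.
\end{enumerate}
The \emph{opening round} starts at $x_0$ and takes $L=\lceil81K^{60}\log K\rceil$ soft steps of squared length $K^{-60}$. It ends at a checkpoint of scale $K^{-20}$.

\medskip
We use two thresholds. The first is $\mu=0$, which gives the kernel. The second is $\mu_0=K^{3001}/\sqrt n$, and with it we abort if a soft space has dimension less than $K^{3000}$. Szarek \cite{Sz} showed that the $l$-th smallest singular value of an $n\times n$ standard Gaussian matrix is at most $Cl/\sqrt n$ with probability $1-Ce^{-cl^2}$, for $l\le n/2$. Each $A_j$ arises from such a matrix by deleting and shrinking rows. So, for $T\le K^{62}$, this kind of abort has probability less than $e^{-K}$.

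We call the walk \emph{sound} as long as it has not aborted and, if there is an opening round, $|f_0|^2\le Km$. The last condition has probability at least $1-1/K$. For the analysis, an aborted walk continues in arbitrary directions, and vectors defined after soundness is lost are set to zero in all bounds.

A checkpoint of scale $\tau$ is \emph{regular} if, with $\lambda=\lambda(\tau)$ and $\kappa=\kappa(\tau)$,
\begin{equation}\label{eq:reg}
\P\{\cN_\lambda(\hat A_j)<\kappa/K\}\le1/\kappa,\qquad\E\,\lambda^2X_\lambda(\hat A_j)\le K(1+\kappa-k).
\end{equation}
For a walk on $P$, every checkpoint is regular by Lemma~\ref{lem:count}.

Finally, call $\xi$ \emph{white of variance $\sigma^2$} if it is centered Gaussian with independent coordinates of variance at most $\sigma^2$, and if, for some $l$, it is independent of $e_l$ and of all the restrictions $A_i|_{e_l^\perp}$. Then
\begin{equation}\label{eq:white}
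\E\|\xi\|^2_{A_i,\lambda}\le\sigma^2\big(\E X_\lambda(A_i)+\lambda^{-2}\big).
\end{equation}

\begin{proposition}\label{prop:round}
Consider a round that ends at a regular checkpoint $j'$ of scale $\tau'$. Assume $\mu\le K^{-50}\lambda(\tau')$ and $\kappa(\tau')\ge K^{60}+K^2j'$. The probability that the walk is sound up to $j'$ and fails the test there is $O(K^{-4})$. On a sound walk,
\begin{equation}\label{eq:struct}
f_{j'}=r'+\xi',\qquad|r'|^2\le K^{-6}\tau'\lambda(\tau')^2,
\end{equation}
where $\xi'$ is white of variance $K^{-15}\tau'^2$ and independent of $J_{j'}$. The correction step from a checkpoint $j$ of scale $\tau$ satisfies
\begin{equation}\label{eq:column}
\delta J_je_{j+1}=r-f_j+\delta\zeta,\qquad|r|^2\le2K^{-10}\tau\lambda(\tau)^2,
\end{equation}
where $\zeta$ is white of variance $K^{-29}\tau$.
\end{proposition}

\begin{proof}
Write $\lambda'=\lambda(\tau')$ and $\kappa'=\kappa(\tau')$, and let $t$ be the sum of the $s_i$ over the soft steps.

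\emph{The residual.} In a $K$-round the test gives $|v|\le\delta/2$, so $\beta$ exists and $|\beta|\le2\delta$. Then \eqref{eq:column} holds with $r=f_j+\delta\hat J_je_{j+1}$ and $\zeta=S(s_j)\Gamma_je_{j+1}$ (or $\zeta=0$ if $j=0$). The vector $\zeta$ is white because $e_{j+1}$ does not depend on $\Gamma_j$, and $s_j\le K^{-29}\tau$. Note that $|r|^2\le2K^{-7}\tau'\lambda'^2$.

Iterating \eqref{eq:f} gives $f_{j'}=r_1+r_2+\xi'$, with the following terms.
\begin{itemize}
\item $r_1=D(t)\tilde r$, where $\tilde r$ is $\cF_j$-measurable and $|\tilde r|\le|r|$.
\item $r_2$ collects the vectors $\delta_iJ_{i-1}e_i$ of the soft steps, so $|r_2|^2\le K^{50}\tau\mu^2\le K^{-49}\tau'\lambda'^2$.
\item $\xi'$ collects $\delta\zeta$ and the $\xi_i$. Its variance is at most $3K^{-18}\tau^2$. Soft steps do not look at values of $P$, so $\xi'$ is independent of $e_0,\dots,e_{j'}$ and of all $A_i|_{e_{j+1}^\perp}$.
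\end{itemize}
In the opening round $t\ge80\log K$. The same decomposition then gives $|r_1+r_2|^2\le K^{-17}\tau'\lambda'^2$, and $\xi'$ has variance at most $K^{-19}\tau'^2$. This proves \eqref{eq:struct}.

\emph{The norm with virtual columns.} Let $M=\hat A_{j'}|_{V_{j+1}^\perp}$, or $M=\hat A_{j'}$ in the opening round. By regularity and interlacing, $\E X_{\lambda'}(M)\le3K/\tau'$. Hence $\E\|\xi'\|^2_{M,\lambda'}\le3K^{-14}\tau'$.

In a $K$-round, $M=D(t)J_{j+1}+S'\Gamma$, where $S'=D(s_{j'})S(t-s_{j'})$ and $\Gamma$ is independent of $\cF_{j+1}$. Also $r_1=S'\hat r$ with $|\hat r|^2\le2|r|^2/t$, and $t\asymp K^{11}\tau'$. Lemma~\ref{lem:noise}(i), with $\kappa_0=\kappa'/2K$, gives
\[
\E\|r_1\|^2_{M,\lambda'}\le C\,\frac{K^{-7}\tau'\lambda'^2}{t}\cdot\frac K{\kappa'}\le CK^{-17}\tau'.
\]
For the other terms use $\|h\|_{M,\lambda'}\le|h|/\lambda'$. In both kinds of round we obtain $\E\|f_{j'}\|^2_{M,\lambda'}\le CK^{-14}\tau'$.

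\emph{Removing the virtual columns.} Write $M=[\hat J_{j'},B]$. Each of the $L$ columns of $B$ is a real vector of norm at most $\mu$, plus a virtual centered Gaussian vector with covariance $\preceq t$. Let $h=f_{j'}$, $R=R_{\lambda'}(\hat J_{j'})$ and $\|\cdot\|=\|\cdot\|_{\hat J_{j'},\lambda'}$.

For some $y$ we have $\|h\|^2_{M,\lambda'}=\|h-By\|^2+|y|^2$. Therefore
\[
\|h\|^2=h^\top R(h-By)+h^\top RBy\le\|h\|_{M,\lambda'}\big(\|h\|+|B^\top Rh|\big).
\]
Given the real data, $\E|B^\top Rh|^2\le L(\mu^2+t)\lambda'^{-2}\|h\|^2\le CK^{-9}\|h\|^2$. So $\|h\|\le2\|h\|_{M,\lambda'}$ with probability $1-O(K^{-9})$. Markov's inequality completes the proof.
\end{proof}

At a small enough scale we can finish without observing further Jacobians.

\begin{proposition}\label{prop:finish}
Let $k=K^{200}$. Let $j\le K^{62}$ be a regular checkpoint at the end of a $K$-round, with scale $\tau\le1/\Theta$. Assume that $J=J_j$ has at least $k/2$ more columns than rows. On $V_j^\perp$ put $Q=\nabla^2P(x_j)$ and $\cQ(w)=f_j+Jw+\frac12Q(w,w)$. Fix $H\succeq0$. Outside an event of probability $O(1/K)$, on a sound walk, $K$ evaluations of $\cQ$ produce $w$ with
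\[
|w|^2\le K^{90}\tau,\qquad\sigma_{\min}(\nabla\cQ(w))^2\ge\tau,\qquad|H^{1/2}\cQ(w)|\le2^{-K}\tau\sqrt{\tr H},
\]
and $|H^{1/2}(Jw+f_j)|\le K^{92}\tau\sqrt{\tr H}$.
\end{proposition}

\begin{proof}
All bounds below hold with probability $1-O(1/K)$. We have $J=\hat J_j+S(s_j)\Gamma_j|_{V_j^\perp}$, with $s_j\asymp K^{-29}\tau$ and $S(s_j)^2\succeq s_j/2$. For $\omega^2=s_jk\le\lambda(\tau)^2$, regularity and interlacing give $\omega^2X_\omega(\hat J_j)\le K^{63}$. By Lemma~\ref{lem:gap}, $X_0(J)\le K^{-106}/\tau$. Then \eqref{eq:struct} gives $|J^+f_j|^2\le K^{89}\tau$.

Choose $v_0\in\ker J$ with $|v_0|^2=\tau$, and iterate
\[
v_{i+1}=v_0-J^+\big(f_j+\tfrac12Q(v_i,v_i)\big).
\]
Put $w=v_K$. Let $u_0,\dots,u_K$ be the Gram--Schmidt basis of $v_0,\dots,v_K$, completed arbitrarily if these are dependent, and let $V_*$ be its span. Each $u_{i+1}$ is determined by the $Q(u_a,u_b)$ with $a,b\le i$. Hence, given $\cF_j$, the vectors $Q(u_a,u_b)$ with $a\le b$ are independent centered Gaussians with covariance $\preceq2$. By Markov's inequality, for $v,v'\in V_*$,
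\[
|J^+Q(v,v')|\le K^{-51}\tau^{-1/2}|v||v'|,\qquad|H^{1/2}Q(v,v')|\le K^2\sqrt{\tr H}\,|v||v'|.
\]
So the iterates stay in the ball $|v|^2\le K^{90}\tau$, and their increments shrink by a factor $K^{-6}$ at each step. Since $Jw+f_j=-\frac12Q(v_{K-1},v_{K-1})$, the two bounds involving $H$ follow.

On $V_*^\perp$ we have $\nabla\cQ(w)=J+|w|\Gamma$, with $\Gamma$ a fresh standard Gaussian matrix. Also $|w|^2\ge\tau$, because $v_0$ is orthogonal to the range of $J^+$. For $\omega^2=|w|^2k$,
\[
\omega^2X_\omega(J|_{V_*^\perp})\le K+1+\omega^2X_0(J)\le K^{185}.
\]
A second use of Lemma~\ref{lem:gap} gives $X_0(\nabla\cQ(w))\le1/\tau$.
\end{proof}

\section{Hitting the reserved equations}

From now on $\eta=e^{-k^3}$.

\begin{lemma}\label{lem:hit}
Let $\nu$ be a probability measure on a set $\Omega$. For $i\le k$, let $\gamma_i$ be independent standard Gaussian vectors in Euclidean spaces, and let $\psi_i(\omega)$ be unit vectors in those spaces. Put $\gamma(\omega)=(\<\gamma_i,\psi_i(\omega)\>)_{i\le k}$. Let $z(\omega)\in\R^k$ satisfy $|z(\omega)|\le1$, and let $\mathcal B(\omega)$ be events. Assume:
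\begin{enumerate}
\item[(a)] $\nu\{|\Pi_W\psi_i|>1/2\}\le e^{-k^{14}}$ for every $i$ and every subspace $W$ with $\dim W\le k^8$;
\item[(b)] $\P(\mathcal B(\omega)\mid\gamma(\omega)=t)\le e^{-3k^2}$ for every $\omega$ and every $|t|\le2$.
\end{enumerate}
Then, with probability $1-O(1/k)$,
\[
\nu\big\{\omega:\ \|\gamma(\omega)-z(\omega)\|_\infty\le\eta\text{ and }\mathcal B(\omega)\text{ does not occur}\big\}\ge e^{-3k^{13}}.
\]
\end{lemma}

\begin{proof}
Put $q=\eta^{2k}$, and start with $W_i=\{0\}$. Suppose that, for some $i$ and some unit vector $u\perp W_i$, the set $\{|\<\psi_i,u\>|\ge k^{-4}\}$ has measure at least $q$. Then add $u$ to $W_i$, condition the measure on this set, and repeat. Since $|\psi_i|=1$, each $W_i$ receives at most $k^8$ vectors. The process thus ends with a measure $\nu'\le q^{-k^9}\nu$.

Condition on the projections $\Pi_{W_i}\gamma_i$, and let $\zeta(\omega)$ be the conditional mean of $\gamma(\omega)$. We have $\E|\zeta(\omega)|^2\le k$. By this and (a), with probability $1-O(1/k)$ the set
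\[
\{\omega:\ |\zeta(\omega)|\le k,\ \max_i|\Pi_{W_i}\psi_i(\omega)|\le1/2\}
\]
has $\nu'$-measure at least $1/2$. Let $\nu''$ be $\nu'$ conditioned on it.

Call $\omega$ a hit if $\|\gamma(\omega)-z(\omega)\|_\infty\le\eta$. On the support of $\nu''$ the conditional variances lie in $[3/4,1]$. So the conditional probability $\pi(\omega)$ of a hit is at least $\eta^ke^{-k^2}$. The variable $Z=\int\mathbf 1_{\rm hit}\,\pi^{-1}\,d\nu''$ has conditional mean $1$.

By the stopping rule, all pairs $(\omega,\omega')$ outside a set of measure $2kq$ have their $k$ conditional covariances bounded by $k^{-4}$ in absolute value. For such a pair, the joint Gaussian density on the two boxes is at most $1+Ck^{-2}$ times the product density. The other pairs contribute at most $2kq\,\eta^{-k}e^{k^2}$ to the second moment. Hence $Z\ge1/2$ with probability $1-O(k^{-2})$.

The hits at which $\mathcal B(\omega)$ occurs contribute at most $2\eta^{-k}e^{k^2}\int\mathbf 1_{{\rm hit}\cap\mathcal B}\,d\nu'$ to $Z$. By (b), this has expectation at most $e^{-k^2}$. So, with the stated probability, the remaining hits have $\nu$-measure at least $q^{k^9}\eta^ke^{-k^2}/8$.
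\end{proof}

Assumption (a) will come from the following observation. Fix $P$ and a subspace $W$ with $\dim W\le K^{2900}$. Consider the soft steps of one round with threshold $\mu_0$, and numbers $c_j$ with $\sum c_j^2\le1$. Then, over the randomness of these steps,
\begin{equation}\label{eq:spread}
\P\Big\{\text{the round does not abort and }\Big|\Pi_W\sum_jc_je_j\Big|>\frac18\Big\}\le\exp(-K^{2900}).
\end{equation}
Indeed, each $e_j$ is conditionally uniform on the sphere of a space of dimension at least $K^{3000}$. Concentration on the sphere gives $|\Pi_We_j|\le1/(8\sqrt L)$ for all $L\le K^{61}$ steps, outside an event of this probability.

\section{Sufficient conditions for approximate solutions}\label{sec:newton}

We use two standard facts about a map $\cP$ between normed spaces. Suppose that $\nabla\cP(u_0)$ has a right inverse $\mathcal R$ of norm at most $\beta$, and that $\|\cP(u_0)\|\le\epsilon$. Suppose also that $\|\nabla^2\cP\|\le\Lambda$ within distance $2\beta\epsilon$ of $u_0$, and that $\beta^2\Lambda\epsilon\le1/8$.
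\begin{itemize}
\item The \emph{chord iteration} $u\leftarrow u-\mathcal R\cP(u)$ stays in that ball and at least halves the residual at each step. Throughout the ball, $\nabla\cP$ has a right inverse of norm at most $2\beta$.
\item If the two dimensions agree, Newton's method converges quadratically to a zero in the ball (Kantorovich).
\end{itemize}

Let $\mathsf L$ be $1$ plus $3p^2$ times the sum of the absolute values of the coefficients of $F$. It bounds $\nabla F$ and $\nabla^2F$ on the ball of radius $1+1/p$. By Markov's inequality, $\log\mathsf L\le d^3$ with probability $1-O(1/d)$.

\begin{lemma}[Certificate]\label{lem:cert}
Let $|x|=1$ and $\sigma=1/\|(\nabla F(x)|_{x^\perp})^{-1}\|_{\rm HS}$. If $|F(x)|\le c\sigma^2/(p\mathsf L)$, for a small absolute constant $c$, then $x$ is an approximate solution.
\end{lemma}
\begin{proof}
Kantorovich's theorem in $x+x^\perp$ gives a zero $z$ on the sphere with $|x-z|\le2c\sigma/(p\mathsf L)$. Let $x'$ be any unit vector within this distance of $z$. Then $\sigma_{\min}(\nabla F(x')|_{x'^\perp})\ge\sigma/2$.

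Write $z/\<z,x'\>=x'+u$, so that $u\perp x'$ and $|u|\le2|x'-z|$. Expanding $F(x'+u)=0$ shows that the Newton increment $v$ at $x'$ satisfies $|v-u|\le\mathsf L|u|^2/\sigma$. Radial projection is a contraction outside the unit ball, so
\[
|\Phi(x')-z|\le4\mathsf L|x'-z|^2/\sigma.
\]
Induction gives the claim.
\end{proof}

Each \emph{run} of our algorithms produces a point $u$ in an affine chart, that is, a hyperplane tangent to the sphere. Let $\cP$ and $\cG$ be scalar multiples of $P$ and $G$ in this chart. The chart and the target of $\cP$ will carry norms that are equivalent to the Euclidean ones up to factors $d^{C}$. Consider the conditions
\begin{enumerate}
\item[(N1)] $\|\cP(u)\|\le\eta$, and $\nabla\cP(u)$ has a right inverse of norm at most $e^k$;
\item[(N2)] $\|\nabla^2\cP\|$ and $\|\nabla^2\cG\|$ are at most $e^k$ within distance $e^{-k}$ of $u$;
\item[(N3)] $|\cG(u)|\le e^k\eta$, $\|\nabla\cG(u)\|\le e^{4k^2}$, and $|\nabla\cG(u)v|\ge e^{-5k^2}\|v\|$ for $v\in\ker\nabla\cP(u)$.
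\end{enumerate}
They imply that the Jacobian of $(\cP,\cG)$ at $u$ has an inverse of norm at most $e^{10k^2}$. So Kantorovich's theorem applies.

After each run, the algorithm takes $\lceil\log^2d\rceil$ Newton steps in the chart, normalizes the result, and checks the certificate. Newton's method does not depend on the norms. Under (N1)--(N3) the residual falls below $\exp(-d^4)$, and the certificate holds.

The algorithm makes $\lceil e^{4k^{13}}\rceil$ independent runs. It returns a certified point if it finds one, and FALSE otherwise. It remains to describe the runs and to show that a fraction $e^{-3k^{13}}$ of them satisfy (N1)--(N3).

\section{Degrees above $\log^{6000}d$}\label{sec:large}

Let $K=\lceil\log^2d\rceil$ and $k=K^{200}$. A run performs the opening round with threshold $\mu_0$. It then performs $K$-rounds with threshold $0$, until the scale $\tau$ is below $d^{-C_1}$, for a large absolute constant $C_1$. There are $O(\log d)$ rounds and $T\le K^{62}$ steps, so the kernels have dimension at least $k/2$. Finally the run computes $w$ as in Proposition~\ref{prop:finish}, with $H=I$.

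By Propositions~\ref{prop:round} and~\ref{prop:finish}, all this succeeds with probability $1-O(1/K)$. By \eqref{eq:global} and Taylor's formula,
\[
|P(x_T+w)|\le d^C\tau^{3/2},\qquad\sigma_{\min}\big(\nabla P(x_T+w)|_{V_T^\perp}\big)\ge\sqrt\tau/2,
\]
where $C$ does not depend on $C_1$. For $C_1$ large, the chord iteration applies. The run takes $2k^3$ chord steps and normalizes the result to a unit vector $x$.

Use the chart $x+x^\perp$ with Euclidean norms, and take $\cP=P$, $\cG=G$. Since $\nabla P(x)x=\diag(p_i)P(x)$ is negligible and $e^k$ exceeds every power of $d$, conditions (N1) and (N2) hold. Call such a run good. With probability $1-O(1/K)$ over $P$, at least half of the runs are good. Let $\nu$ be the law of a good run given $P$. It does not depend on $G$.

For a reserved equation, $G_i(x)=\<\gamma_i,x^{\otimes p_i}\>/\sqrt{p_i\theta_i}$. Apply Lemma~\ref{lem:hit} with $\psi_i=x^{\otimes p_i}$ and $z=0$.

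To check (a), note that $x$ lies within $o(1)$ of a combination $\sum c_je_j$ of the opening directions. By \eqref{eq:spread}, $|\Pi_{W'}x|\le1/4$ with $\nu$-probability at least $1-e^{-k^{14}}$, for any fixed $W'$ of dimension at most $16k^8$. Given a space $W$ of tensors with $\dim W\le k^8$, let $\Sigma$ be the partial trace of $\Pi_W$ over all factors but the first. Let $W'$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue at least $1/16$. Then $\dim W'\le16k^8$. For unit $\phi$ we have $|\Pi_W(y\otimes\phi)|^2\le y^\top\Sigma y$. Splitting the first factor of $x^{\otimes p_i}$ along $W'$ gives $|\Pi_Wx^{\otimes p_i}|\le|\Pi_{W'}x|+1/4$.

For (b), let $\mathcal B$ be the event that a derivative bound in (N3) fails. The rows of $\nabla G(x)|_{x^\perp}$ are independent of each other and of $G(x)$, with covariances $I/\theta_i$. Markov's inequality controls the upper bound. For the lower bound, consider any $k\times k$ matrix $M$ with independent Gaussian rows of covariance $\succeq1/(2p)$. Bounding the distance of each row from the span of the others gives
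\begin{equation}\label{eq:sq}
\P\{\sigma_{\min}(M)\le e^{-4k^2}\}\le Ck^{3/2}\sqrt p\,e^{-4k^2}.
\end{equation}
So (b) holds, and the algorithm succeeds with probability $1-O(1/K)$.

\section{Degrees at most $\log^{6000}d$}\label{sec:small}

Let
\[
K=\lceil\log^{6000}d\rceil\ge p,\qquad K_0=\lfloor\log^{1/6000}d\rfloor,\qquad k=K_0^{200}.
\]
Every fixed power of $K$ is smaller than $e^k$, than $2^{K_0}$, and than every positive power of $n$. Fix absolute constants $1\ll\alpha_1\ll\alpha_2\ll\alpha_3\ll\alpha_4$, each large in terms of the previous ones. Exponents denoted $C$ do not depend on them. In this section, ``with high probability'' means with probability $1-O(K_0^{-1/4})$.

\subsection{The algorithm}
The first three phases form a single walk on $P$, with threshold $\mu_0=K^{3001}/\sqrt n$. Phase 1 is performed once and is shared by all runs.
\begin{enumerate}
\item Perform the opening round and then $K$-rounds, until the scale is below $K^{\alpha_4}/n$. Choose the sign of each soft direction so that $\<G(x_{j-1}),\nabla G(x_{j-1})e_j\>\le0$. Call the final index $T_0$ and the final scale $\tau_0$.
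\item Perform $K$-rounds, ignoring $G$, until the scale is below $K^{\alpha_3}/n$. Call the final index $T_1$.
\item Perform $K_0$-rounds until the scale is below $K^{\alpha_1}/n$. Call the final index $T$ and the final scale $\tau_*$.
\item Solve $P=0$ near $x_T$, reusing the directions $e_1,\dots,e_{T_1}$, as described in Section~\ref{sec:four}.
\end{enumerate}
Phase 3 has $O(1)$ rounds, so $T-T_1\le k/4$. Also $T\le K^{62}$. By Proposition~\ref{prop:round}, the walk is sound with high probability.

Put $t_j=s_j+\dots+s_T$, $c_j=\<x_T,e_j\>$, $\ell_j=\sqrt n\,\delta_j$, and $\delta_0=1$. The schedule gives
\begin{gather*}
K^{-C}\delta_j\le c_j\le\delta_j,\qquad e^{t_1}\le K^C,\qquad\delta_i\le K^C\delta_j\quad(i\ge j),\\
\ell_j\ge K^{\alpha_3/2-C}\quad(j\le T_1),\qquad K^{\alpha_1/2-C}\le\ell_j\le K^{\alpha_3/2+C}\quad(j>T_1).
\end{gather*}

The tangent space at $x_T$ is the direct sum of $W=V_T^\perp$ and the lines spanned by $b_j=e_j-c_jx_T$, for $1\le j\le T$. On it define
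\[
\cP(u)=nP(x_T+u/\sqrt n),\qquad\cG(u)=\sqrt n\,G(x_T+u/\sqrt n).
\]
Write $J=J_T$, $\cJ=\sqrt nJ$ and $Q=\nabla^2\cP(0)|_{W\times W}$. Let $\mathsf Y=\spn(b_j:j\le T_1)$ and $B=\nabla\cP(0)|_{\mathsf Y}$. With $a=K^{\alpha_2}$, set
\[
H_L=(\cJ\cJ^\top+a^2)^{-1/2},\qquad H_R=(\cJ^\top\cJ+a^2)^{-1/2},
\]
and define the norms
\[
\|h\|_-=|H_L^{1/2}h|,\qquad\Big\|w+\sum_jy_jb_j\Big\|_+=|H_R^{-1/2}w|+\Big(\sum_j\ell_j^2y_j^2\Big)^{1/2}\quad(w\in W).
\]
Then $\|h\|_-\le|h|$ and $|u|\le\|u\|_+$. Let $U$ be the span of the left singular vectors of $\cJ$ with singular value at most $a$, left kernel included. Let $\cT=\{2^i\tau_*:i\ge0\}\cap(0,2]$.

\subsection{Bounds at the end of the walk}

\begin{proposition}\label{prop:apriori}
With high probability the following bounds hold.
\begin{enumerate}
\item[(a)] $\tr H_L+\tr H_R\le K^C$ and $\|\cP(0)\|_-\le K^{\alpha_1+C}$. Also $\tau\|f_T\|^2_{J,\lambda(\tau)}\le K^C\tau_*^2$ for $\tau\in\cT$.
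\item[(b)] $\|\nabla\cP(0)b_j\|_-\le K^C\ell_j$ for all $j$.
\item[(c)] $\|\nabla^2\cP(0)(b_j,u)\|_-\le K^C\|u\|_+$ for all $j$ and $u$.
\item[(d)] $\|Q(w,w')\|_-\le K^Ca^{-1}\|w\|_+\|w'\|_+$ for $w,w'\in W$.
\item[(e)] $\|\Pi_UBy\|_-\ge K^{-C}\|y\|_+$ for $y\in\mathsf Y$.
\end{enumerate}
\end{proposition}

We prove the upper bounds first in the norms of the Gaussian matrices $A_j$, and then transfer them to $J$. Write $[h]_{j,\tau}^2=\tau\|h\|^2_{A_j,\lambda(\tau)}$. By \eqref{eq:white} and Lemma~\ref{lem:count}, a white vector of variance $\sigma^2$ has $\E[\xi]^2_{j,\tau}\le C\sigma^2$. Every vector satisfies $[r]^2_{j,\tau}\le|r|^2/\kappa(\tau)$.

We will also use the following inequality. If $\|M\|\le C\sqrt n$ and $k/\Theta\le\tau'\le1$, then
\begin{equation}\label{eq:dyadic}
n^{-1/2}\big(MM^\top+\lambda(\tau')^2\big)^{-1/2}\preceq K\sum_{\tau=2^i\tau'\in[\tau',2]}\tau R_{\lambda(\tau)}(M).
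\end{equation}
To see this, for a singular value $\sigma$ keep a single term with $\lambda(\tau)^2\asymp\sigma^2+\lambda(\tau')^2$, and use $\tau\ge\lambda(\tau)/\sqrt{2\Theta}$. The norm condition holds for all $A_j$ with probability $1-Te^{-n}$.

\begin{lemma}\label{lem:persist}
Let $\tau\in\cT$, and let $h$ be $\cF_{j-1}$-measurable with $[h]_{j-1,\max(\tau,t_j)}\le\rho$ for a constant $\rho$. Then $\E[D(t_j)h]^2_{T,\tau}\le C\rho^2$.
\end{lemma}
\begin{proof}
Let $t=t_j$ and $\tau'=\max(\tau,t)$. Write $h=A_{j-1}v+r$, with $|v|^2\le\rho^2/\tau'$ and $|r|^2\le\rho^2\kappa(\tau')$. We have $A_T=D(t)A_{j-1}+S(t)\Gamma$.

By Lemmas~\ref{lem:noise}(i) and~\ref{lem:count}, the term with $v$ contributes at most $C\tau|v|^2(1+t/\tau)\le C\rho^2$. The term with $r$ contributes at most $|r|^2/\kappa(\tau)\le\rho^2$ if $\tau\ge t$. If $\tau<t$, the same lemmas bound it by $C\tau|r|^2/(t\kappa(\tau))\le C\rho^2$. The exceptional probability in Lemma~\ref{lem:noise} is negligible here, because $\kappa(\tau)\ge K$.
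\end{proof}

\begin{lemma}\label{lem:transfer}
There is a real event of high probability on which, for all $\tau\in\cT$ and all $h\in\R^m$,
\[
\P\big\{\|h\|_{J,\lambda(\tau)}\le2\|h\|_{A_T,\lambda(\tau)}\ \big|\ \text{real data}\big\}\ge1/2.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count} and interlacing, we may assume that $\lambda^2X_\lambda(J)\ge\kappa(\tau)/24$ for all $\tau\in\cT$, where $\lambda=\lambda(\tau)$. Fix $\tau$, and write $R=R_\lambda(J)$ and $\|\cdot\|=\|\cdot\|_{J,\lambda}$.

The remaining columns of $A_T$ are $A_Te_j=h_j+\Xi_j$. Here $h_j=D(t_j)J_{j-1}e_j$ is real, and the $\Xi_j$ are independent virtual Gaussians with covariances $S(t_j)^2$. Put $\sigma_j^2=1+\tr(S(t_j)^2R)$. The covariance of $R^{1/2}\Xi_j$ has operator norm at most $24p/\kappa(\tau)$ times its trace.

In $\R^m\oplus\R^T$, consider the vectors $(R^{1/2}\Xi_j,\mathbf e_j)/\sigma_j$, together with an orthonormal basis of $R^{1/2}\spn(h,h_1,\dots,h_T)$. Their Gram matrix differs from the identity by $O(T^2p/\kappa(\tau))=o(1)$ in expected squared Hilbert--Schmidt norm. With conditional probability at least $1/2$ it is therefore $\succeq1/2$, and then
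\begin{equation}\label{eq:star}
\|h\|^2_{A_T,\lambda}\ge\frac12\min_y\Big\{\Big\|h-\sum_jy_jh_j\Big\|^2+\sum_j\sigma_j^2y_j^2\Big\}=:\frac12\|h\|_*^2.
\end{equation}
The norm $\|\cdot\|_*$ is given by the matrix $R_*=(R^{-1}+\sum_jh_jh_j^\top/\sigma_j^2)^{-1}$. If $\sum_j\|h_j\|_*^2/\sigma_j^2\le1/2$, then $R\preceq2R_*$ and the lemma follows. It remains to bound this sum, for all $\tau\in\cT$ at once.

A soft step contributes at most $\mu_0^2/\lambda^2$, which is negligible when $\alpha_1$ is large.

Now consider a correction step $j$, of scale $\tau_j$, in a round with parameter $K_j\in\{K,K_0\}$. Here $K_j^{10}\tau_j/2\le t_j\le1/p$, so $\sigma_j^2\ge1+ct_j/\tau$. By \eqref{eq:struct} and \eqref{eq:column}, $\delta_jJ_{j-1}e_j$ is the sum of two white vectors of variance at most $K_j^{-15}\tau_j^2$ and a vector of squared norm at most $CK_j^{-6}\tau_j^2\kappa(\tau_j)$. Lemma~\ref{lem:persist} gives
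\[
\E[h_j]^2_{T,\tau}\le CK_j^{-6}\tau_j^2/\delta_j^2=CK_j^3\tau_j.
\]
By \eqref{eq:star}, $\|h_j\|_*^2$ is at most four times the conditional expectation of $\|h_j\|^2_{A_T,\lambda}$. So the expected contribution of the correction steps, summed over $\cT$, is at most
\[
C\sum_j\sum_{\tau\in\cT}\frac{K_j^3\tau_j}{\tau+t_j}\le C\sum_jK_j^{-7}\Big(1+\log\frac{t_j}{\tau_*}\Big)\le CK^{-7}\log^2d+CK_0^{-7}\log\log d.
\]
Markov's inequality completes the proof.
\end{proof}

We use the lemma as follows. For real vectors $g_i$, put $Z=\sum_i\|g_i\|^2_{J,\lambda}$ and $Z'=\sum_i\|g_i\|^2_{A_T,\lambda}$. The part of $Z$ coming from the indices that satisfy the inequality of the lemma has conditional mean at least $Z/2$. So $Z'\ge Z/16$ with conditional probability at least $1/3$. An upper bound on $Z'$ thus transfers to $Z$, at the cost of a factor $16$ in the bound and a factor $3$ in the failure probability.

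\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
We use Markov's inequality with a loss $K^C$. This allows union bounds over all steps and dyadic scales.

\emph{Part (a).} The trace bounds follow from \eqref{eq:dyadic} and Lemma~\ref{lem:count}. By \eqref{eq:struct}, $[\Delta f_T]_{T,\tau}\le K^C\tau_*$ for $\tau\in\cT$. Here and below, $\Delta$ denotes a deterministic diagonal matrix of norm at most $K^C$. Now transfer the bound and apply \eqref{eq:dyadic}.

\emph{Derivatives along the walk.} We claim that, for $s_i\le\tau\le K$ and $|\beta|\in\{1,2\}$,
\begin{equation}\label{eq:birth}
[\Delta J_{i-1}e_i]_{i-1,\tau}\le K^C\delta_i,\qquad[\Delta\,\partial^\beta A(x_{i-1})e_i]_{i-1,\tau}\le K^C,
\end{equation}
where $\partial^\beta$ is a derivative in the coordinates $y_1,\dots,y_{i-1}$.

For a soft step, the first bound follows from $|J_{i-1}e_i|\le\mu_0\le\delta_i$. For a correction step it follows from \eqref{eq:struct} and \eqref{eq:column}.

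For the second bound, Gaussian regression gives $\partial^\beta A(x_{i-1})=\Delta'A_{i-1}+\Delta''\Gamma$. Here $\Gamma$ is standard Gaussian and independent of $A_{i-1}$, and $\Delta',\Delta''$ are matrices of the same kind as $\Delta$. The first term is covered already. For the second, put $\lambda_i=\lambda(s_i)$ and $Z=(A_{i-1}^\top A_{i-1}+\lambda_i^2)^{-1/4}$. By \eqref{eq:dyadic} and the first bound, $\tr Z^2\le K^C\sqrt n$ and
\[
|Z^{-1}e_i|^2\le\lambda_i+(J_{i-1}e_i)^\top(A_{i-1}A_{i-1}^\top+\lambda_i^2)^{-1/2}J_{i-1}e_i\le\lambda_i+K^C\sqrt n\,\delta_i^2\le K^C\lambda_i.
\]
With $\lambda=\lambda(\tau)\ge\max(\lambda_i,K^{-C}\tau\sqrt n)$, Chevet's inequality gives
\[
\|R_\lambda(A_{i-1})^{1/2}\Delta\Delta''\Gamma Z\|^2_{\rm op}\le K^C\Big(\frac{X_\lambda(A_{i-1})}{\lambda_i}+\frac{\tr Z^2}{\lambda^2}\Big)\le\frac{K^C}{\tau\lambda_i}.
\]
This is an operator norm bound, so the dependence of $e_i$ on $\Gamma$ does not matter. Multiplying the last two displays proves \eqref{eq:birth}.

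Now differentiate \eqref{eq:expand} at $x_T$. By homogeneity,
\[
\partial_jP(x_T)=D(t_j)J_{j-1}e_j+\sum_{i>j}c_ie^{t_i/2}D(t_i)\,\partial_jA(x_{i-1})e_i+\sum_{i\ge j}\partial_jY_i(x_T).
\]
The vector $\partial_jY_i(x_T)$ is white of variance $K^C\delta_i^2$, since $y_i^2$ divides $Y_i$. Apply Lemma~\ref{lem:persist} to each of the other terms, set to zero when \eqref{eq:birth} fails. We obtain $[\Delta\partial_jP(x_T)]_{T,\tau}\le K^C\delta_j$ for $\tau\in\cT$.

Likewise, $\partial_j\partial_lP(x_T)$ is a sum of white vectors of variance $K^C$ and of terms $D(t_i)\partial^\beta A(x_{i-1})e_i$, with $|\beta|\in\{1,2\}$ and coefficients at most $K^C$. Hence $[\Delta\partial_j\partial_lP(x_T)]_{T,\tau}\le K^C$.

Euler's identities express radial derivatives as diagonal multiples of lower derivatives, so the same bounds hold in the directions $b_j$. Transferring them and applying \eqref{eq:dyadic} proves (b), and proves (c) for $u\in\spn(b_l)$.

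\emph{Part (c) for $u\in W$.} Let $\Gamma$ be the derivative of $A$ at $x_T$ in the tangent direction $b_j$. It is independent of $A_T$, its entries are independent with variance at most $1$, and it agrees with $\nabla^2\cP(0)(b_j,\cdot)$ on $W$. By \eqref{eq:dyadic}, it suffices to show that, for $\tau,\tau'\in\cT$,
\[
\tau\tau'\tr\big(R_{\lambda(\tau)}(J)\,\Gamma\,(J^\top J+\lambda(\tau')^2)^{-1}\Gamma^\top\big)\le K^C .
\]
By transfer we may replace the first $J$ by $A_T$. The second inverse, extended by zero, is at most $(A_T^\top A_T+\lambda(\tau')^2)^{-1}$. Given $A_T$, the resulting expression has mean at most $\tau X_{\lambda(\tau)}(A_T)\,\cN_{\lambda(\tau')}(A_T)/\kappa(\tau')$. Now use Lemma~\ref{lem:count}.

\emph{Part (d).} The tensor $Q$ is a symmetrized standard Gaussian tensor, independent of $\cF_T$. The Sudakov--Fernique inequality bounds the expectation of its weighted norm by
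\[
C(\tr H_L+\tr H_R)^{1/2}\max(\|H_L\|,\|H_R\|)\le K^C/a.
\]

\emph{Part (e).} The walk observes only $P(x_t)$ at a checkpoint $t<T$, and only $J_t$ at the other indices $t<T$. At $x_T$ we let it observe both. Condition on these observations and on the external data. The equations then remain independent Gaussian polynomials. Each keeps its original covariance on the space of polynomials annihilated by all the observed functionals.

We exhibit polynomials of degree $q=p_i$ in this space. Define the linear forms
\[
z_t=\<\cdot,e_t\>/c_t,\qquad z=\<\cdot,x_T\>,\qquad\pi_t=\<\cdot,\Pi_{V_t^\perp}x_T\>.
\]
For $0\le t<T$, put
\[
\phi_t=\begin{cases}(z_t-z_{t+1})\,z_{t+1}\,z^{q-2},&t\text{ a checkpoint},\\[2pt]
\frac12(z_t^2-z_{t+1}^2)z^{q-2}-\frac{q-2}2(z_t-z_{t+1})^2\pi_tz^{q-3},&\text{otherwise}.\end{cases}
\]
At $x_l$ with $l<t$ we have $z_t=z_{t+1}=0$, so $\phi_t$ and its derivative vanish. At $x_l$ with $l>t$ we have $z_t=z_{t+1}$. So $\phi_t$ vanishes there, and its derivative is a multiple of $z_t-z_{t+1}$, which is zero on $V_l^\perp$. At $x_t$ we have $z_{t+1}=\pi_t=0$. In the first case the value vanishes. In the second case the derivative vanishes on $V_t^\perp$, because $z=\pi_t$ on that space. So $\phi_t$ is annihilated by every observation.

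Moreover $\nabla\phi_t(x_T)=z_t-z_{t+1}$. For $y=\sum y_jb_j$, the polynomial $\phi=\sum_{t<j}\phi_t$ therefore satisfies $\nabla\phi(x_T)y=-y_j/c_j$. In the Weyl norm, for which $\sqrt{p_i\theta_i}P_i$ is a standard Gaussian vector, a product of linear forms has norm at most the product of their norms. So $\|\phi\|\le K^C\delta_j^{-2}$. It follows that $(By)_i$ has conditional standard deviation at least $K^{-C}\ell_j|y_j|$, for each $j\le T_1$.

Hence $B=(B_0+K^{-C}\Gamma)\diag(\ell_j)$ in the basis $(b_j)$, where $\Gamma$ is standard Gaussian and independent of $(B_0,U)$. Szarek's bound and interlacing give $\dim U\ge ca$, which is much larger than $T$. Projecting onto the orthogonal complement of the columns of $\Pi_UB_0$ in $U$ shows that $\sigma_{\min}(\Pi_U(B_0+K^{-C}\Gamma))\ge K^{-C}\sqrt a$ with high probability. Finally, $\|h\|_-\ge|h|/\sqrt{2a}$ on $U$.
\end{proof}

Here is the consequence that lets us reuse $\mathsf Y$. Let $E:W\to\R^m$ satisfy $\|E\|_{+\to-}\le a^{-1/4}$. By (d), this covers $E=Q(w',\cdot)$ whenever $\|w'\|_+\le a^{2/3}$. Then, for $w\in W$ and $y\in\mathsf Y$,
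\begin{equation}\label{eq:elliptic}
\|w+y\|_+\le K^C\big(\|(\cJ+E)w+By\|_-+\sqrt a\,|w|\big).
\end{equation}
Indeed, let $\rho$ be the quantity in parentheses. We have $\|\Pi_U\cJ w\|_-\le\sqrt a|w|$ and $\|w\|_+\le\|\cJ w\|_-+\sqrt a|w|$. So (e) and (b) give
\[
\|y\|_+\le K^C(\rho+a^{-1/4}\|w\|_+),\qquad\|w\|_+\le\rho+a^{-1/4}\|w\|_++K^C\|y\|_+.
\]
Since $\alpha_2$ is large, the terms with $a^{-1/4}$ can be absorbed.

\subsection{Phase 4}\label{sec:four}
Let $\Pi$ be the orthogonal projection of $\R^m$ onto the complement of the range of $B$. On $\R\oplus W$, consider the homogeneous quadratic system
\[
\tilde P(\sigma,w)=\Pi\big(\sigma^2f_T+\sigma Jw+\tfrac12Q(w,w)\big).
\]
Given $\cF_T$, its value and Jacobian at $(1,0)$ are fixed. Its other coefficients have the law of Section~2 for degree two. Its Jacobian $\Pi J$ has $k-(T-T_1)\ge3k/4$ more columns than rows.

Start a new walk on $\tilde P$ at $(1,0)$, keeping the functions $\kappa$ and $\lambda$. By Proposition~\ref{prop:apriori}(a), the test \eqref{eq:test} holds there at a scale $\tau_1=K^{O(1)}\tau_*$ in $\cT$, with an absolute exponent. Perform $K_0$-rounds with threshold $0$ until the scale is below $1/\Theta$. This takes $O(1)$ rounds. Then apply Proposition~\ref{prop:finish}, with $H=\Pi H_L\Pi$.

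\medskip\noindent\emph{Regularity.} At each checkpoint after the start, $\hat A=\alpha\Pi J+\sqrt s\,\Gamma$, with $\alpha\in[1/2,1]$ and $s\asymp K_0^{10}\tau_1$. By Lemma~\ref{lem:count} at dyadic scales and interlacing, with high probability
\[
\cN_\omega(\Pi J)\ge c\sqrt\Theta\,\omega\quad(\sqrt s\le\omega\le Cs\sqrt\Theta),\qquad sX_{\omega_1}(\alpha\Pi J)\le\tfrac16\quad(\omega_1=K_0^{1/4}s\sqrt\Theta).
\]
Here we used that $\sqrt{\Theta s}$ is much larger than $T+k$. Condition on $\cF_T$, and let $\tau$ be the scale of the checkpoint.

If $\Theta\tau\le k$, the kernel alone gives $\cN_{\lambda(\tau)}(\hat A)\ge\kappa(\tau)/4$. Otherwise $\kappa(\tau)\asymp\sqrt\Theta\,\lambda(\tau)$, and Lemma~\ref{lem:deformed} gives $\cN_{\lambda(\tau)}(\hat A)\ge c\kappa(\tau)$ with probability $1-e^{-c\kappa(\tau)}$. Lemma~\ref{lem:noise}(ii) with $\omega=\omega_1$ then yields
\[
\E\,\lambda^2X_\lambda(\hat A)\le C\big(1+\lambda^2/s+K_0^{1/2}\Theta\tau\big)\le CK_0^{1/2}(1+\Theta\tau).
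\]
So \eqref{eq:reg} holds with $K_0$ in place of $K$, and Propositions~\ref{prop:round} and~\ref{prop:finish} apply.

\medskip\noindent\emph{The zero of the model.} Put $\cQ(w)=\cP(0)+\cJ w+\frac12Q(w,w)$. Represent the points of the new walk as multiples of $(1,w_i/\sqrt n)$. With high probability, the final point $w_*$ satisfies
\begin{equation}\label{eq:model}
|w_*|\le K^{\alpha_1+C},\qquad\|\Pi\cQ(w_*)\|_-\le K^C2^{-K_0},\qquad\sigma_{\min}(\Pi\nabla\cQ(w_*))\ge1/K.
\end{equation}
We claim that also $\|w_*\|_+\le a^{2/3}$.

Each of the $O(K_0^{40})$ increments $v$, including the last, has $|v|\le K^{\alpha_1+C}$. If $w_i$ is its starting point, it also satisfies
\[
\Pi(\cJ+Q(w_i,\cdot))v=\Pi h\quad\text{for some $h$ with }\|h\|_-\le K^{2\alpha_1+C}.
\]
For soft steps, $h=0$. For the other steps this follows from \eqref{eq:struct}, \eqref{eq:column} and the last bound of Proposition~\ref{prop:finish}. We use Proposition~\ref{prop:apriori}(a) for the initial residual, and $\tr H_L\le K^C$ for the white terms.

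As long as $\|w_i\|_+\le a^{2/3}$, inequality \eqref{eq:elliptic} gives $\|v\|_+\le K^{\alpha_1+C}\sqrt a$. These bounds sum to less than $a^{2/3}$, so the claim follows by induction.

Let $y_*\in\mathsf Y$ solve $\cQ(w_*)+By_*=\Pi\cQ(w_*)$, and put $u_*=w_*+y_*$. Applying \eqref{eq:elliptic} with $E=\frac12Q(w_*,\cdot)$ gives $\|u_*\|_+\le a$.

Next, with $E=Q(w_*,\cdot)$, we show that $\mathcal M=[\cJ+E,B]$ has a right inverse of norm at most $a^2$. Let $\mathcal R_0=\cJ^+(I-\Pi_U)$, which has norm at most $\sqrt2$ from $\|\cdot\|_-$ to $\|\cdot\|_+$. Given $h$, put $h'=(I+E\mathcal R_0)^{-1}h$. Then
\[
(\cJ+E)\mathcal R_0h'=h-\Pi_Uh',\qquad|\Pi_Uh'|\le C\sqrt a\,\|h\|_-.
\]
By \eqref{eq:model}, we can solve $\mathcal M(w+y)=\Pi_Uh'$ with $|w|\le CK\sqrt a\,\|h\|_-$. Then \eqref{eq:elliptic} gives $\|w+y\|_+\le K^Ca\|h\|_-$.

\medskip\noindent\emph{From the model to $\cP$.} By \eqref{eq:global}, $\|\nabla^3\cP\|_{\rm op}\le K^C$. Together with (c) and (d), this gives $\|\nabla^2\cP\|\le a^2$ in the weighted norms, on the ball $\|u\|_+\le2a$. If one argument lies in $\mathsf Y$, the bound improves by a factor $K^{C-\alpha_3/2}$, because $\ell_j$ is large for $j\le T_1$. Since $\alpha_3\gg\alpha_2$, replacing $\cP(w+y)$ by $\cP(w)+By$ changes the value, and the derivative on $W\oplus\mathsf Y$, by at most $a^{-21}$ on this ball.

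The difference $\cP-\cQ$ on $W$ consists of terms of degree at least three. These are independent of $w_*$ and of the norms. The entries of their value and derivative at $w_*$ are independent Gaussians with standard deviation at most $n^{-2/5}$. By the trace bounds in (a), they contribute at most $n^{-1/3}$ with high probability. Altogether,
\[
\|\cP(u_*)\|_-\le a^{-20},\qquad\big\|\nabla\cP(u_*)|_{W\oplus\mathsf Y}-\mathcal M\big\|_{+\to-}\le a^{-20}.
\]

Let $\mathcal R$ be the pseudoinverse of $\nabla\cP(u_*)|_{W\oplus\mathsf Y}$. It gives the solution of least Euclidean norm, so $|\mathcal Rh|\le2a^2\|h\|_-$. Inequality \eqref{eq:elliptic} survives a perturbation of this size and gives $\|\mathcal R\|_{-\to+}\le a^3$.

The run ends with $2k^3$ chord steps from $u_*$, using $\mathcal R$. Its output $u$ satisfies (N1) and (N2), where the bound for $\cG$ comes from \eqref{eq:global}. Moreover, \eqref{eq:elliptic} holds for $\nabla\cP(u)|_{W\oplus\mathsf Y}$.

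\medskip\noindent\emph{The kernel.} Let $v=w+\sum_{j\le T}y_jb_j$ lie in $\ker\nabla\cP(u)$. From $\<v,e_0\>=-c_0\sum c_jy_j$ we get $|(y_j)_j|\le K^C|v|$. So the part of $v$ with $j>T_1$ has $\|\cdot\|_+$-norm at most $K^{\alpha_3/2+C}|v|$. Apply \eqref{eq:elliptic} to the rest of $v$, using $\|\nabla\cP(u)\|_{+\to-}\le a^4$. This gives $\|v\|_+\le K^{\alpha_3}|v|$.

Let $T'$ be the last index of the first round of Phase 2. For $j\le T'$ we have $\ell_j\ge K^{\alpha_4/2-C}$. Also $|\sum c_jy_j|\le\sqrt{T/n}\,\|v\|_+$. Therefore
\begin{equation}\label{eq:kernel}
\|v\|_+\le K^{\alpha_3}|v|,\qquad|\Pi_{V_{T'}}v|\le|v|/10\qquad\text{for }v\in\ker\nabla\cP(u).
\end{equation}

Call a run good if all these conclusions hold. With high probability over $P$ and Phase 1, at least half of the runs are good.

\subsection{The reserved equations}
Let $V=V_{T_0}$ and $G^\circ=G-G\circ\Pi_V$. The $j$-th sign depends on $G$ only through $G|_{V_j}$, and Phases 2--4 ignore $G$. So $G^\circ$ has its original law, given $P$, $G|_V$ and the random choices of the algorithm.

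\begin{lemma}\label{lem:steer}
With high probability, $|G(x_{T_0})|^2\le\tau_0$, and $\|\nabla G(x)|_V\|\le K^C$ for all $x\in V$ with $|x|\le1+1/p$.
\end{lemma}
\begin{proof}
Put $g_j=G(x_j)$. Given the past, $\nabla G(x_{j-1})e_j$ is, up to the chosen sign, a centered Gaussian vector with covariance $\diag(1/\theta_i)$. By the analogue of \eqref{eq:f},
\[
\E\big[|g_j|^2\mid\text{past}\big]\le|g_{j-1}|^2+2k\delta_j^2-p^{-1/2}\delta_j|g_{j-1}|,
\]
where the last term is present only for soft steps.

Suppose that $|g|^2\le\tau$ at the start of a round of scale $\tau$, and let $\rho^2=K^{13}\tau$. By the maximal inequality for supermartingales, $|g|$ exceeds $\rho$ during the round with probability $O(K^{-2})$. Let $u_j$ be the expectation of $|g_j|^2$ on the event that this has not yet happened. On soft steps, of length $\delta=K^{-15}\sqrt\tau$,
\[
u_j\le\Big(1-\frac{\delta}{\rho\sqrt p}\Big)u_{j-1}+2k\delta^2.
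\]
After $K^{40}$ steps, $u_j\le Ck\sqrt p\,\delta\rho\le CK^{-7}\tau$. So $|g|^2\le\tau/K$ at the end of the round, with probability $1-O(K^{-2})$. The opening round is treated in the same way, with $\rho^2=K^4$ and $\E|g_0|^2\le k$. This proves the first bound.

For a fixed sequence of signs, $V$ is independent of $G$. The supremum in the second bound then has median at most $K^C$, by \eqref{eq:global} in dimension $T_0+1$. By Gaussian concentration, it exceeds a larger power of $K$ with probability at most $4^{-T}$. Take a union bound over the signs.
\end{proof}

Let $\nu$ be the law of a good run, given $P$, Phase 1 and $G|_V$. Write the output as $x=x_T+u/\sqrt n=x'+x''$, with $x'\in V$ and $x''\perp V$. We have $|x''|^2\asymp K^{10}\tau_0$. The unit vector $\psi=x''/|x''|$ lies within $o(1)$ of a combination $\sum c_j'e_j$ of the soft directions of the first round of Phase 2, where the $c_j'$ are deterministic and $\sum c_j'^2\le1$.

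The point $x'$ lies within $2a/\sqrt n$ of $\sigma x_{T_0}$, for some $\sigma\in[0,1]$. So Lemma~\ref{lem:steer} gives $|G(x')|\le2\sqrt{\tau_0}$.

Let $\gamma_i$ be the standard Gaussian coefficient vector of $G_i^\circ$. Write $G_i^\circ(x)=\sigma_i\<\gamma_i,\psi_i\>$ with $|\psi_i|=1$. Let $\gamma_i'=\sqrt{\theta_i}\,\nabla G_i(x_{T_0})|_{V^\perp}$, which is a standard Gaussian subvector of $\gamma_i$. Since $|x-x_{T_0}|\le n^{-2/5}$ and $p\le K$, we have $\sigma_i\asymp|x''|/\sqrt{\theta_i}$, and
\begin{equation}\label{eq:linear}
\<\gamma_i,\psi_i\>=\<\gamma_i',\psi\>+o(1),\qquad\sqrt{\theta_i}\,\nabla G_i^\circ(x)v=\<\gamma_i',\Pi_{V^\perp}v\>+o(|v|).
\end{equation}
The error terms here are centered Gaussians with standard deviations of the indicated size.

Apply Lemma~\ref{lem:hit} with $z_i=-G_i(x')/\sigma_i$. We have $|z|\le1$, because $\sigma_i\ge cK^4\sqrt{\tau_0}$. A hit gives $|\cG(u)|\le e^k\eta$. Assumption (a) follows from \eqref{eq:linear} and \eqref{eq:spread}.

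For (b), let $\mathcal B$ be the event that a derivative bound in (N3) fails, and condition on $\gamma(\omega)=t$ with $|t|\le2$. The rows of $\nabla\cG(u)=\nabla G(x)$ remain independent Gaussians. Their means have norm at most $K^C$, and their covariances are $\preceq C$. So the expected squared norm of $\nabla\cG(u)$, as a map from $\|\cdot\|_+$, is at most $K^C(1+\tr H_R+T)$. Markov's inequality gives the upper bound in (N3).

The vector $\psi$ lies within $o(1)$ of $V_{T'}$. By \eqref{eq:kernel} and \eqref{eq:linear}, each row restricted to $\ker\nabla\cP(u)$ therefore has conditional covariance $\succeq1/(2p)$. Then \eqref{eq:sq} and the first bound in \eqref{eq:kernel} give the lower bound in (N3).

So (b) holds, and the algorithm succeeds with high probability.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rand}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
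Sections~\ref{sec:large} and~\ref{sec:small} give the success probability. By Lemma~\ref{lem:cert}, every point returned is an approximate solution.

Horner's rule and the Baur--Strassen theorem \cite{BS} evaluate $F$, $\nabla F$ and $\nabla^2F(w,\cdot)$ in $O(N)$ operations. The linear algebra of a step takes $O(d^3)=O(N)$ operations, since $N\ge(d-1)\binom{d+1}2$. A run has polylogarithmically many steps.

In Section~\ref{sec:small} there are $\exp(O(\sqrt{\log d}))$ runs. In Section~\ref{sec:large} there are $\exp(O(\log^{5200}d))$ runs, while $N\ge2^{\min(p,d-1)}\ge\exp(c\log^{6000}d)$. In both cases the total cost is $N^{1+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p\ge d^2$ the statement is contained in \cite[Theorem 1]{MS}. For any fixed $d$ and $p$, the search algorithm of \cite[Theorem 3]{MS} solves the square system with probability $1-\varepsilon$ in bounded time. So we may assume that $p<d^2$, and that $d$ is so large that Theorem~\ref{thm:rand} fails with probability at most $\varepsilon/2$. It remains to remove the randomness.

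Let $\chi$ be the sum of the squares of the $N_1$ Gaussian variables $a^{(1)}$ defining $F_1$. It is independent of $F_1/\sqrt\chi$ and of the other equations. Replace $F_1$ by $\sqrt{\chi'/\chi}\,F_1$, where $\chi'$ is a sum of squares of $N_1$ Gaussians drawn by the algorithm. The new system has the original law, is independent of $\chi$, and has the same approximate solutions. Run the algorithm of Theorem~\ref{thm:rand} on it. Let $t\ge N$, polynomial in $N$, bound the number of operations of this procedure.

Fix the input and all the random numbers but one. The values of that number for which a certified point is returned form a union of $2^{O(t)}$ intervals. Indeed, there are at most $2^t$ computation paths. Each is described by $O(t)$ equations and inequalities of degree at most two in $O(t)$ variables, and so has $2^{O(t)}$ connected components \cite{BO}.

We may therefore replace the Gaussians, one at a time, by discrete variables whose distribution functions are within $2^{-Ct}$ of the Gaussian one. The success probability changes by at most $t2^{-t}$. Each such variable can be computed from $O(t)$ fair bits in $t^{O(1)}$ operations, by bisection on the Taylor series of the Gaussian distribution function.

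Finally, $\chi$ has a unimodal density bounded by $1$. So the fractional part of $2^t\chi$ is within $O(2^{-t})$ of uniform in total variation. We read the required $O(t^2)$ bits from its binary expansion by doubling and comparing, and return FALSE if $\chi>2^t$. The resulting algorithm is deterministic and runs in polynomial time.
\end{proof}

\appendix
\section{Tools: Random matrix theory}

We use two elementary facts. First, if $g$ is standard Gaussian, $0\preceq Y\preceq I$ and $\tr Y>2$, then
\begin{equation}\label{eq:inv}
\E\frac1{g^\top Yg}=\int_0^\infty\det(I+2sY)^{-1/2}ds\le\int_0^\infty(1+2s)^{-\tr Y/2}ds=\frac1{\tr Y-2}.
\end{equation}
Second, for a random variable $Z\ge0$ and a number $z\ge2$,
\begin{equation}\label{eq:tail}
\E[Ze^{-Z}]\ge z\,\E[e^{-Z};Z\le z]\quad\Longrightarrow\quad\P\{Z\le z/4\}\le e^{-z/4}.
\end{equation}
Indeed, $\E[Ze^{-Z}]\le\frac z2\E[e^{-Z};Z\le z/2]+\frac z2e^{-z/2}$. So the hypothesis gives $\E[e^{-Z};Z\le z/2]\le e^{-z/2}$.

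Below, $A$ is a fixed matrix and $\Gamma$ is standard Gaussian, unless stated otherwise.

\begin{lemma}\label{lem:noise}
Let $M=A+S\Gamma$, with $S$ diagonal and $S^2\preceq t$. For $\kappa_0>0$, put
\[
\Upsilon=\kappa_0^{-1}+t\lambda^{-2}\,\P\{\cN_\lambda(M)<\kappa_0+3\}.
\]
\begin{enumerate}
\item[(i)] For fixed $v$ and $r$,
\[
\E\|Av+Sr\|^2_{M,\lambda}\le3|v|^2\big(1+t\,\E X_\lambda(M)+t\lambda^{-2}\big)+3|r|^2\Upsilon.
\]
\item[(ii)] If also $S^2\succeq t/2$ and $tX_\omega(A)\le1/6$, then
\[
\E\,\lambda^2X_\lambda(M)\le CX_\omega(A)\big(\lambda^2+t+\lambda^2\omega^2\Upsilon/t\big).
\]
\end{enumerate}
\end{lemma}
Part (i) also holds for $A,v,r$ random and independent of $\Gamma$, with $|v|$ and $|r|$ replaced by deterministic upper bounds.

\begin{proof}
Write $Av+Sr=Mv-S\Gamma v+Sr$. The first term has norm at most $|v|$. The vector $\Gamma v$ is independent of $M|_{v^\perp}$, so $\E\|S\Gamma v\|^2_{M,\lambda}\le t|v|^2(\E X_\lambda(M)+\lambda^{-2})$.

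For the last term, write $M=M'+Srg^\top/|r|$, where $g=\Gamma^\top r/|r|$ is independent of $M'$. Let $Y=\lambda^2(M'^\top M'+\lambda^2)^{-1}$. Using the test vector $|r|Yg/(g^\top Yg)$ in \eqref{eq:norm} gives
\[
\|Sr\|^2_{M,\lambda}\le|r|^2/(g^\top Yg).
\]
Since $M$ and $M'$ agree on $g^\perp$, we have $\tr Y\ge\cN_\lambda(M)-1$. Apply \eqref{eq:inv} when $\tr Y\ge\kappa_0+2$, and use the bound $t|r|^2/\lambda^2$ otherwise. This proves (i).

For (ii), decompose each vector of an orthonormal basis as $Av+r$, optimally for $\|\cdot\|_{A,\omega}$. Then $\sum|v|^2\le X_\omega(A)$ and $\sum|r|^2\le\omega^2X_\omega(A)$. Sum (i) over the basis, and absorb the term $3tX_\omega(A)\,\E X_\lambda(M)$ into the left side.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $M=A+S\Gamma$ have at least $k/4$ more columns than rows, with $S$ diagonal and $t/2\preceq S^2\preceq t$. Suppose that $\omega^2X_\omega(A)\le l\le k/K$ for $\omega^2=tk$. Then $X_0(M)\le Kl/(tk)$ with probability $1-O(1/K)$.
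\end{lemma}
\begin{proof}
Take $\lambda^2=tk/(Kl)$ and $\kappa_0=k/5$ in Lemma~\ref{lem:noise}(ii). Then $\Upsilon=5/k$, and $\E\lambda^2X_\lambda(M)\le C/K$. When $\lambda^2X_\lambda(M)\le1/2$, all singular values are at least $\lambda$. In that case $X_0(M)\le2X_\lambda(M)\le\lambda^{-2}$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $M$ be $m\times n$, with independent centered Gaussian rows of covariance $I/\theta_i'$, where $\theta_i\le\theta_i'\le\theta_ie^{\theta_i\tau}$. With $\lambda=\lambda(\tau)$ and $\kappa=\kappa(\tau)$,
\[
\P\{\cN_\lambda(M)\le\kappa/12\}\le e^{-\kappa/12},\qquad\E\,\lambda^2X_\lambda(M)\le C(\kappa-k).
\]
\end{lemma}
\begin{proof}
Let $R=R_\lambda(M)$ and $Z=\cN_\lambda(M)=k+\sum_i\lambda^2R_{ii}$. Let $M_i$ be $M$ without row $i$, and let $Y_i=\lambda^2(M_i^\top M_i+\lambda^2)^{-1}$. Then $Z_i=\tr Y_i$ lies in $[Z,Z+1]$. The Schur complement formula gives
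\[
\lambda^2R_{ii}=\Big(1+\frac{g^\top Y_ig}{\theta_i'\lambda^2}\Big)^{-1},
\]
with $g$ standard Gaussian and independent of $M_i$.

If $Z_i\le\kappa$, Jensen's inequality gives $\E[\lambda^2R_{ii}\mid M_i]\ge\theta_i\tau/(1+\theta_i\tau)$. Multiply by $e^{-Z_i}$ and sum over $i$ to get
\[
\E[Ze^{-Z}]\ge(\kappa/e)\,\E[e^{-Z};Z\le\kappa-1].
\]
The first claim follows from \eqref{eq:tail}. It implies $\E(Z-2)^{-1}\le C/\kappa$. Then \eqref{eq:inv} gives $\E\lambda^2R_{ii}\le C\min(1,\theta_i'\tau)\le C\min(1,\theta_i\tau)$, and we sum over $i$.
\end{proof}

\begin{lemma}\label{lem:deformed}
Let $M=A+\sqrt s\,\Gamma$ be $m_1\times m_2$, with $m_2\ge m_1$. Suppose that
\[
\cN_\omega(A)\ge c_1\rho\omega+m_2-m_1+5\qquad\text{for }\sqrt s\le\omega\le\lambda+s\rho.
\]
Then $\P\{\cN_\lambda(M)<c\rho\lambda\}\le e^{-c\rho\lambda}$ whenever $\rho\lambda\ge C$, where $c$ and $C$ depend only on $c_1$.
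\end{lemma}
\begin{proof}
Delete columns until there are five more rows than columns. This only lowers $\cN_\lambda(M)$, and it leaves $\cN_\omega(A)\ge c_1\rho\omega$. By rotational invariance we may take $A$ diagonal, with entries $a_i$.

Let $R=R_\lambda(M)$, $Z=\lambda^2X_\lambda(M)=\cN_\lambda(M)+5$, and $\beta=1+sZ/\lambda^2$. Define $Z_i$ and $\beta_i$ in the same way for the matrix $M'$ obtained by deleting row and column $i$. Then $Z_i\ge5$ and $|Z-Z_i|\le1$.

Let $M_i$ be $M$ without row $i$, and put $Y=(M_i^\top M_i+\lambda^2)^{-1}$. Two Schur complements give
\[
\frac1{\lambda^2R_{ii}}\le1+2a_i^2Y_{ii}+2s\,g^\top Yg,\qquad Y_{ii}=\frac1{\lambda^2+s\lambda^2g'^\top R_\lambda(M')g'},
\]
where $g$ and $g'$ are standard Gaussians, independent of each other and of $M'$. Given $M'$, we have $\E[s\,g^\top Yg]\le\beta_i$, and $\E Y_{ii}\le C/(\lambda^2\beta_i)$ by \eqref{eq:inv}. By Jensen's inequality,
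\[
\E[\lambda^2R_{ii}\mid M']\ge\frac c{\beta_i}\cdot\frac{\lambda^2\beta_i^2}{\lambda^2\beta_i^2+a_i^2}.
\]
Multiply by $e^{-Z_i}$, replace $Z_i$ by $Z$ at the cost of a constant factor, and sum over $i$. This gives
\[
\E[Ze^{-Z}]\ge c\,\E\big[\beta^{-1}\cN_{\lambda\beta}(A)\,e^{-Z}\big].
\]
When $Z\le\rho\lambda$ we have $\sqrt s\le\lambda\beta\le\lambda+s\rho$, so $\beta^{-1}\cN_{\lambda\beta}(A)\ge c_1\rho\lambda$. Now apply \eqref{eq:tail}.
\end{proof}

\end{document}
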